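\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Generic convergence without convexity]{Generic convergence of Lax-Oleinik type semigroups without convexity, and rates of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the large time behavior of $u_t+H(x,u_x)=0$ on a closed manifold of any dimension, for coercive Hamiltonians that need not be convex. For a $C^\infty$-generic Hamiltonian, the stationary equation has exactly one solution up to constants, and every solution of the evolution equation converges to it once its linear drift is removed. Thus Fathi's convergence theorem, which is false without convexity, holds generically. We also obtain polynomial rates of convergence for almost every perturbation of finite smoothness, with exponents that are asymptotically optimal in this generality. For positive definite Lagrangians with a typical potential, this gives polynomial rates for the Lax-Oleinik semigroup and for the operators of Wang and Yan, with no assumption on the Aubry set.
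\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq1$. We consider Hamiltonians $H:T^*M\to\R$, $(x,p)\mapsto H(x,p)$, subject to only two conditions:
\begin{itemize}
\item[(H1)] \textbf{Continuity}. $H$ is continuous on $T^*M$.
\item[(H2)] \textbf{Coercivity}. $H(x,p)\to+\infty$ as $|p|\to+\infty$, uniformly in $x$.
\end{itemize}
No convexity in $p$ is assumed. Solutions are always understood in the viscosity sense. For $u\in C(M)$, let $(x,t)\mapsto T_tu(x)$ be the solution of
\begin{equation}\label{evo}
w_t+H(x,w_x)=0
\end{equation}
with initial value $u$. By the theorem of Lions, Papanicolaou and Varadhan \cite{LPV}, there is exactly one constant $c(H)$ for which the equation
\begin{equation}\label{sta}
H(x,u_x)=c(H)
\end{equation}
has a solution. If $H$ is conjugate to a $C^2$ positive definite superlinear Lagrangian $L$, then
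\begin{equation}\label{LO}
T_tu(x)=\inf_{\gamma(t)=x}\Big\{u(\gamma(0))+\int_0^tL(\gamma,\dot\gamma)\,ds\Big\}
\end{equation}
is the Lax-Oleinik semigroup (L-O semigroup for short), and the solutions of \eqref{sta} are the backward weak KAM solutions.

\begin{definition}
The Hamiltonian $H$ is \emph{convergent} if, for every $u\in C(M)$, the functions $T_tu+c(H)t$ converge uniformly as $t\to+\infty$. The limit solves \eqref{sta}, and we denote it by $\bar u$.
\end{definition}

Fathi \cite{Fat98} proved that positive definite Hamiltonians are convergent; see also \cite{NR,DS}. Barles and Souganidis \cite{BS}, and later Barles, Ishii and Mitake \cite{BIM}, replaced strict convexity by structure conditions that allow certain nonconvex Hamiltonians. Some condition is needed: $\sin(x-t)$ solves $w_t+|w_x+2|-2=0$ on $\R/2\pi\Z$, see \cite{BS}. These structure conditions are one-sided convexity or concavity requirements relative to the critical level, and a general Hamiltonian does not satisfy them. To our knowledge, it has not been known whether nonconvergence is exceptional or can persist on an open set of smooth Hamiltonians.

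The stationary equation presents a similar gap. In the positive definite case, Ma\~n\'e's theorem on minimizing measures \cite{Man} implies that, after adding a generic potential, the solution of \eqref{sta} is unique up to constants. That argument rests on convex duality. Without convexity even the vanishing discount limit, which always exists in the convex case \cite{DFIZ}, can fail to exist \cite{Zil}.

A third question, raised by Wang and Yan \cite{WY}, is how fast the convergence is. They obtained the rate $1/t$ when the Aubry set is a quasi-periodic torus. They also introduced a new L-O operator which converges for time-periodic Lagrangians, where the L-O semigroup may diverge \cite{FM}. For time-independent Lagrangians the rate is exponential if the Aubry set consists of finitely many hyperbolic fixed points \cite{IS}. Chen and Zhu \cite{CZ} recently proved the sharp rate $1/t$ when hyperbolic periodic orbits are allowed as well. For the genericity of this hypothesis in the $C^2$ topology see \cite{Con,Gen}, and for the corresponding discounted problem see \cite{Ni}. All these estimates require a description of the dynamics on the Aubry set.

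The aim of this paper is to answer the three questions for typical Hamiltonians. We show that
\begin{itemize}
\item convergence and uniqueness are generic among coercive Hamiltonians, in every dimension and in every smoothness class;
\item after a typical perturbation of finite smoothness the convergence has a polynomial rate, whatever the underlying dynamics is.
\end{itemize}

\subsection{Convergence and uniqueness}

For $q\in\{0,1,\dots,\infty\}$, let $\mathcal H^q$ be the set of coercive $C^q$ Hamiltonians with the strong Whitney $C^q$ topology. It is open in $C^q(T^*M)$, hence a Baire space. Our main result is the following.

\begin{theorem}\label{th-main}
For each $q\in\{0,1,\dots,\infty\}$ there is a residual subset of $\mathcal H^q$ every element $H$ of which has the following properties. Equation \eqref{sta} has a solution $u_*$ which is unique up to additive constants, and for every $u\in C(M)$ there is a constant $a$ such that
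\[
\lim_{t\to+\infty}\|T_tu+c(H)t-u_*-a\|_\infty=0 .
\]
\end{theorem}

The theorem follows from two more precise statements. The first concerns an explicit curve through an arbitrary Hamiltonian. Put
\[
\Phi_\lambda(h)=\int_0^he^{\lambda y}\,dy,\qquad\lambda\geq0 .
\]
Thus $\Phi_0(H)=H$. The Hamiltonians $\Phi_\lambda(H)$ all satisfy (H1) and (H2), and they all have the same stationary solutions.

\begin{theorem}\label{th-count}
Let $H$ satisfy \textup{(H1)} and \textup{(H2)}. Then $\Phi_\lambda(H)$ is convergent for all but countably many $\lambda\geq0$.
\end{theorem}

The exceptional set can contain any prescribed countable set (Example \ref{ex-count}).

The second statement is a quantitative form of generic uniqueness. The word \emph{prevalent} is the infinite-dimensional substitute for ``of full measure''; it is recalled in Section 2. We write $\osc f=\max f-\min f$.

\begin{theorem}\label{th-pot}
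Let $H$ satisfy \textup{(H1)} and \textup{(H2)}, and let $r\in\{0,1,\dots,\infty\}$. There is a prevalent set $\mathcal P^r(H)\subset C^r(M)$ such that the following holds for $V\in\mathcal P^r(H)$ and $c=c(H+V)$.
\begin{itemize}
\item[(1)] The solution $u_*$ of $H(x,u_x)+V=c$ is unique up to constants.
\item[(2)] If $r<\infty$, $0<\theta<\frac1{r+2n+1}$ and $K>0$, there is $C>0$ such that
\[
\osc(v-u_*)\leq C\eps^\theta
\]
for all $\eps>0$ and all $K$-Lipschitz $v$ with $c-\eps\leq H(x,v_x)+V\leq c+\eps$.
\item[(3)] The solutions $u_a$ of $au+H(x,u_x)+V=c$ converge uniformly as $a\to0^+$.
\end{itemize}
Moreover, the potentials with property \textup{(1)} form a residual subset of $C^r(M)$.
\end{theorem}

Potentials alone cannot make an arbitrary $H$ convergent (Example \ref{ex-sharp}). This is why Theorem \ref{th-main} perturbs the whole Hamiltonian.

\subsection{Rates of convergence}

Combining the two perturbations gives a rate.

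\begin{theorem}\label{th-rate}
Let $H$ satisfy \textup{(H1)} and \textup{(H2)}, and let $r<\infty$ and $V\in\mathcal P^r(H)$. Denote by $T^\lambda_t$ and $c_\lambda$ the semigroup and the critical value of $\Phi_\lambda(H+V)$.
\begin{itemize}
\item[(1)] Let $u$ be Lipschitz. For almost every $\lambda\geq0$,
\[
\|T^\lambda_tu+c_\lambda t-\bar u\|_\infty=O(t^{-\theta})\qquad\text{for all }\ \theta<\frac1{2r+5n+3}.
\]
\item[(2)] For almost every $\lambda\geq0$, every $\gamma<1/n$ and every $R>0$, the same error is $O((\log t)^{-\gamma})$ uniformly over all $R$-Lipschitz $u$.
\end{itemize}
\end{theorem}

The exponents must depend on $r$. On $\T^2$, for $r\geq4$, the exponent in Theorem \ref{th-pot}(2) cannot exceed $1/(r-1)$, and the one in Theorem \ref{th-rate}(1) cannot exceed $1/(2r-3)$ (Example \ref{ex-sharp}). Both are therefore asymptotically optimal as $r\to\infty$.

In the positive definite case the parameter $\lambda$ is not needed, and the polynomial rate is uniform in $u$. Let $L(x,v,t)$ be $C^2$, positive definite and superlinear in $v$, and either independent of $t$ or $1$-periodic in $t$. In the periodic case we assume that its Hamiltonian satisfies $|\partial_tH|\leq C(1+|H|)$. This makes the Euler-Lagrange flow of $L-V$ complete for every $C^2$ potential $V$. Let $T_t$ be given by \eqref{LO} for the Lagrangian $L-V$, and let $c$ be the critical value. The new L-O operators of \cite{WY} are
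\[
\tilde T_tu=\min_{t\leq\sigma\leq2t}(T_\sigma u+c\sigma),\qquad
U^u_k(x,\tau)=\min_{j\in\Z,\ k\leq j\leq2k}\big(T_{\tau+j}u(x)+c(\tau+j)\big)
\]
in the time-independent and the time-periodic case respectively, where $\tau\in[0,1]$. We denote their limits by $\bar u$ as well.

\begin{theorem}\label{th-ton}
Let $2\leq r<\infty$.
\begin{itemize}
\item[(1)] If $L$ is time-independent, then for prevalent $V\in C^r(M)$ and every $0<\theta<\frac1{r+2n+1}$ there is $C>0$ such that, for all $u\in C(M)$ and $t\geq1$,
\[
\|T_tu+ct-\bar u\|_\infty\leq Ct^{-\theta/2},\qquad\|\tilde T_tu-\bar u\|_\infty\leq Ct^{-\theta}.
\]
\item[(2)] If $L$ is time-periodic, then for prevalent $V\in C^r(M\times\mathbb S^1)$ and every $0<\theta<\frac1{r+2n+3}$ there is $C>0$ such that, for all $u\in C(M)$ and $k\geq1$,
\[
\|U^u_k-\bar u\|_\infty\leq Ck^{-\theta}.
\]
\end{itemize}
\end{theorem}

For exceptional potentials the convergence can be arbitrarily slow (Example \ref{ex-slow}). We do not claim that the exponents in Theorem \ref{th-ton} are optimal. Nor do we know whether the logarithm in Theorem \ref{th-rate}(2) can be replaced by a power.

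\medskip

Let us indicate the ideas and their precedents. Theorem \ref{th-count} comes from an inequality between solutions of two different equations at two different times. It shows that the upper limit of the solution for one value of $\lambda$ lies below the lower limit for every smaller value. In \cite{BS,BIM} a solution is compared with its own time shifts, and the structure conditions make that comparison strict. Here strictness comes from changing $\lambda$. The passage from monotonicity in a parameter to a conclusion for most of its values is in the spirit of Struwe's trick \cite{Str}.

Theorem \ref{th-pot} uses the fact that the derivatives of the critical value along a partition of unity add up to one. This device is borrowed from Wegner's estimate \cite{Weg} for random Schr\"odinger operators. The closest nonconvex results we know concern games with finitely many states: generic uniqueness of the bias vector, due to Akian, Gaubert and Hochart \cite{AGH}, and the smoothed analysis of Loff and Skomra \cite{LS}. Prevalence has been used in ergodic optimization by Bochi and Zhang \cite{BZ} and by Morris \cite{Mor}.

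The paper is arranged as follows. Section 2 fixes notation and collects standard facts. Section 3 treats the stationary equation and proves Theorem \ref{th-pot}. Section 4 proves Theorems \ref{th-count}, \ref{th-main} and \ref{th-rate}. Section 5 proves Theorem \ref{th-ton}, and Section 6 contains the examples.

\section{Notation and terminology}

We denote by $D^+f(y)$ and $D^-f(y)$ the superdifferential and the subdifferential of a continuous function $f$. The inequality $G(y,f_y)\leq a$ means that $G(y,P)\leq a$ for all $y$ and all $P\in D^+f(y)$. The inequality $G(y,f_y)\geq a$ means that $G(y,P)\geq a$ for all $y$ and all $P\in D^-f(y)$. Both are preserved under locally uniform limits of $f$ and $G$. The letter $C$ stands for a positive constant whose value may change.

A subset of $C^r(N)$, where $N$ is a closed manifold, is \emph{prevalent} \cite{HSY} if it contains a Borel set $\mathcal P$ with the following property. There is a compactly supported Borel probability measure $\nu$ on $C^r(N)$ such that, for every $W\in C^r(N)$, we have $W+V\in\mathcal P$ for $\nu$-almost every $V$. Prevalent sets are dense.

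Under (H1) and (H2) the following facts are standard; see \cite{Bar,Tra}.
\begin{itemize}
\item[(F1)] $T_t$ is order preserving and commutes with the addition of constants. A Lipschitz subsolution (supersolution) of \eqref{evo} lies below (above) the solution with the same initial value. If $|H-H'|\leq\eta$, the two semigroups satisfy $\|T_tu-T'_tu\|_\infty\leq\eta t$.
\item[(F2)] If $H(x,u_x)\leq b$, then $u$ is $K$-Lipschitz with $K=\max\{|p|:H(x,p)\leq b\}$.
\item[(F3)] Let $u$ be $R$-Lipschitz, and let $b_-\leq H(x,p)\leq b_+$ for $|p|\leq R$. Then $u-b_+t\leq T_tu\leq u-b_-t$. The function $T_tu(x)$ is Lipschitz in $(x,t)$, and it is $K$-Lipschitz in $x$ with $K=\max\{|p|:H(x,p)\leq b_+\}$.
\end{itemize}

By (F1), $\max(T_tu-T_tv)$ is nonincreasing in $t$ and $\min(T_tu-T_tv)$ is nondecreasing. In particular, let $u_*$ solve \eqref{sta}. Then $T_tu+c(H)t$ is bounded and $\osc(T_tu-u_*)$ is nonincreasing. If the latter tends to $0$, then $T_tu+c(H)t$ converges to a function $\bar u=u_*+\mathrm{const}$, and
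\begin{equation}\label{osc}
\|T_tu+c(H)t-\bar u\|_\infty\leq\osc(T_tu-u_*).
\end{equation}

We use doubling of variables in the following form.

\begin{lemma}\label{le-double}
Let $v,w$ be locally Lipschitz functions on a manifold $Y$, and let $v-w$ have a local maximum at $y$. Then there are $P\in T_y^*Y$ and two sequences $(y_k,P_k)$, $(y'_k,P'_k)$ converging to $(y,P)$, with $P_k\in D^+v(y_k)$ and $P_k'\in D^-w(y'_k)$.
\end{lemma}

\begin{proof}
In a chart, let $(y_k,y'_k)$ maximize $v(a)-w(b)-k|a-b|^2-|a-y|^2$ over $a,b$ in a small closed ball centered at $y$. Since $w$ is Lipschitz there, $k|y_k-y_k'|$ is bounded. Since $y$ is the only maximum point of $v-w-|\cdot-y|^2$ in the ball, both sequences tend to $y$. Take $P_k'=2k(y_k-y'_k)$ and $P_k=P_k'+2(y_k-y)$, and pass to a subsequence.
\end{proof}

\section{The stationary equation}

To cover the time-periodic case at the same time, we work in a slightly more general setting. Let $N$ be a closed connected Riemannian manifold of dimension $d$, let $G:T^*N\to\R$ be continuous, and fix $r\in\{0,1,\dots,\infty\}$. Instead of coercivity we assume:
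\begin{itemize}
\item[(E)] For every $V\in C^r(N)$ there is a constant $c(V)$ such that $G(y,u_y)+V=c(V)$ has a Lipschitz solution.
\end{itemize}
Applying Lemma \ref{le-double} at a maximum point of the difference of two solutions gives $c(V')-c(V)\leq\max(V'-V)$. Hence $c(V)$ is unique, nondecreasing in $V$ and $1$-Lipschitz for the supremum norm. Also $c(V+a)=c(V)+a$ for constants $a$.

We call $v$ an \emph{$\eps$-subsolution} for $V$ if $G(y,v_y)+V\leq c(V)+\eps$. We call $w$ an \emph{$\eps$-supersolution} for $V$ if $G(y,w_y)+V\geq c(V)-\eps$. An \emph{$\eps$-solution} is a function with both properties.

\subsection{An estimate at one scale}

Let $\delta>0$ be small, and let $z_1,\dots,z_J$ be a maximal $\delta$-separated subset of $N$. Then $J\leq C\delta^{-d}$, and every point of $N$ is within $\delta$ of some $z_j$. Choose a smooth partition of unity $\chi_1,\dots,\chi_J\geq0$ such that $\chi_j$ vanishes outside the ball $B(z_j,2\delta)$ and
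\begin{equation}\label{bump}
\Big\|\sum_j\xi_j\chi_j\Big\|_{C^m}\leq C_m\delta^{-m}\qquad\text{for all }\xi\in[0,1]^J,\ m\geq0 .
\end{equation}

Fix $K,\eps>0$. Let $E_{ij}$ be the set of $V\in C^r(N)$ which admit a $K$-Lipschitz $\eps$-subsolution $v$ and a $K$-Lipschitz $\eps$-supersolution $w$ with
\begin{equation}\label{Eij}
v(z_j)=w(z_j)=0,\qquad v(z_i)-w(z_i)\geq6K\delta .
\end{equation}
It is closed, by the Arzel\`a-Ascoli theorem. Put
\[
\mathcal B(K,\delta,\eps)=\bigcap_{j}\bigcup_{i}E_{ij}.
\]
If $V\notin\mathcal B(K,\delta,\eps)$, there is a point $z=z_j$ such that
\begin{equation}\label{good}
\max_N(v-w)\leq(v-w)(z)+8K\delta
\end{equation}
for all $K$-Lipschitz $\eps$-subsolutions $v$ and $\eps$-supersolutions $w$.

\begin{proposition}\label{pr-weg}
Let $W\in C^r(N)$, $A>0$ and $V_\xi=W+A\sum_j\xi_j\chi_j$. Then
\[
\mathrm{Leb}\{\xi\in[0,1]^J:V_\xi\in\mathcal B(K,\delta,\eps)\}\leq\frac{C\eps}{A\,\delta^{2d+1}},
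\]
where $C$ depends only on $N$.
\end{proposition}

\begin{proof}
Write $c(\xi)=c(V_\xi)$, and regard $E_{ij}$ and $\mathcal B=\mathcal B(K,\delta,\eps)$ as compact subsets of $[0,1]^J$.

Step 1. Fix $i,j$ and a line $\ell$ parallel to the $j$-th coordinate axis. We claim that
\begin{equation}\label{line}
\mathrm{Leb}\big(c(E_{ij}\cap\ell)\big)\leq4\eps\,(1+\delta^{-1}\diam N).
\end{equation}
For each $\xi\in E_{ij}\cap\ell$ choose $v_\xi,w_\xi$ as in \eqref{Eij}. Suppose that $\xi,\xi'\in E_{ij}\cap\ell$ satisfy $c(\xi')-c(\xi)>2\eps$. Let $y$ be a maximum point of $v_\xi-w_{\xi'}$. Lemma \ref{le-double} gives $P$ with
\[
G(y,P)+V_\xi(y)\leq c(\xi)+\eps<c(\xi')-\eps\leq G(y,P)+V_{\xi'}(y).
\]
Thus $V_\xi(y)\neq V_{\xi'}(y)$. The two potentials differ by a multiple of $\chi_j$, so $y\in B(z_j,2\delta)$. Both $v_\xi$ and $w_{\xi'}$ vanish at $z_j$, and therefore $\max(v_\xi-w_{\xi'})\leq4K\delta$. It follows that
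\[
w_{\xi'}(z_i)\geq v_\xi(z_i)-4K\delta\geq w_\xi(z_i)+2K\delta .
\]
All the numbers $w_\xi(z_i)$ have absolute value at most $K\diam N$. Hence a subset of $c(E_{ij}\cap\ell)$ whose points are more than $2\eps$ apart has at most $1+\delta^{-1}\diam N$ elements. Taking a maximal such subset proves \eqref{line}.

Step 2. The function $c(\xi)$ is Lipschitz and nondecreasing in each variable. So the integral of $\partial_jc$ over $E_{ij}\cap\ell$ equals the left side of \eqref{line}. By Fubini's theorem,
\[
\int_{E_{ij}}\partial_jc\,d\xi\leq C\eps/\delta .
\]
Since $\sum_j\chi_j=1$, we have $c(\xi+(s,\dots,s))=c(\xi)+As$. By Rademacher's theorem, $\sum_j\partial_jc=A$ almost everywhere. Finally, $\mathcal B\subset\bigcup_iE_{ij}$ for every $j$, and $\partial_jc\geq0$. Therefore
\[
A\,\mathrm{Leb}(\mathcal B)=\sum_j\int_{\mathcal B}\partial_jc\,d\xi\leq\sum_{i,j}\int_{E_{ij}}\partial_jc\,d\xi\leq CJ^2\eps/\delta .\qedhere
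\]
\end{proof}

\subsection{Stability for prevalent potentials}

\begin{proposition}\label{pr-stab}
Assume \textup{(E)}. There is a prevalent Borel set $\mathcal P\subset C^r(N)$ with the following property. For each $V\in\mathcal P$ and $K>0$ there is a function $\varrho$, with $\varrho(\eps)\to0$ as $\eps\to0^+$, such that
\begin{equation}\label{stab}
\osc(f-u_*)\leq\varrho(\eps)+2\|f-v\|_\infty+2\|f-w\|_\infty
\end{equation}
whenever $f\in C(N)$, and $u_*$, $v$, $w$ are $K$-Lipschitz and are respectively a solution, an $\eps$-subsolution and an $\eps$-supersolution for $V$. If $r<\infty$, then $\varrho(\eps)\leq C_\theta\eps^\theta$ for every $0<\theta<\frac1{r+2d+1}$.
\end{proposition}

\begin{proof}
For all large integers $l$, let $\{\chi_{l,j}\}_j$ be the partition of unity at scale $\delta_l=2^{-l}$. Put
\[
A_l=\begin{cases}l^{-2}\delta_l^{\,r},&r<\infty,\\2^{-l^2},&r=\infty,\end{cases}\qquad\quad\eps_l=l^{-2}A_l\,\delta_l^{2d+1}.
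\]
Let the $\xi_{l,j}$ be independent and uniformly distributed in $[0,1]$. By \eqref{bump}, the series
\begin{equation}\label{probe}
\sum_lA_l\sum_j\xi_{l,j}\chi_{l,j}
\end{equation}
converges in $C^r(N)$ uniformly in $\xi$. Its law $\nu$ is therefore compactly supported.

Let $\mathcal P$ be the set of $V$ which, for every positive integer $K$, belong to only finitely many of the closed sets $\mathcal B(K,\delta_l,\eps_l)$. Fix $W\in C^r(N)$ and condition on all levels of \eqref{probe} other than $l$. Proposition \ref{pr-weg} gives
\[
\nu\{V:W+V\in\mathcal B(K,\delta_l,\eps_l)\}\leq Cl^{-2}.
\]
By the Borel-Cantelli lemma, $\mathcal P$ is prevalent.

Let $V\in\mathcal P$. We may take $K$ to be an integer. Let $\eps_{l+1}<\eps\leq\eps_l$ with $l$ large. Apply \eqref{good} at scale $\delta_l$ to the pairs $(v,u_*)$ and $(u_*,w)$. This gives
\begin{align*}
\max(f-u_*)&\leq(f-u_*)(z)+8K\delta_l+2\|f-v\|_\infty,\\
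\max(u_*-f)&\leq(u_*-f)(z)+8K\delta_l+2\|f-w\|_\infty .
\end{align*}
Adding these yields \eqref{stab} with $\varrho(\eps)=16K\delta_l$. For the remaining values of $\eps$, which are bounded away from $0$, take $\varrho(\eps)=4K\diam N$. If $r<\infty$, then $\eps_l=l^{-4}\delta_l^{r+2d+1}$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-pot}]
Take $N=M$ and $G=H$. Then $c(V)=c(H+V)$ is defined for every continuous $V$. Assertions (1) and (2) hold on $\mathcal P$, by \eqref{stab} with $f=v=w$.

For each $j\geq1$, consider the potentials for which any two solutions $u,u'$ satisfy $\osc(u-u')<1/j$. Their set is open, by (F2) and the Arzel\`a-Ascoli theorem. It is dense because it contains $\mathcal P$. Hence (1) holds on a residual set.

For (3), let $\mathcal P^r(H)$ be the set of $V\in\mathcal P$ for which the limit
\begin{equation}\label{dir}
\lim_{a\to0^+}\frac{c(V+af)-c(V)}a
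\end{equation}
exists for every $f\in C(M)$. Since $c$ is $1$-Lipschitz, it is enough to require this for the finite rational combinations $f$ of the $\chi_{l,j}$, which are dense in $C(M)$. Thus $\mathcal P^r(H)$ is a Borel set. For each such $f$, apply Rademacher's theorem in the finitely many variables $\xi_{l,j}$ involved, and then Fubini's theorem. We find that, for any $W$, the limit \eqref{dir} exists at $\nu$-almost every translate of $W$. So $\mathcal P^r(H)$ is prevalent.

Let $V\in\mathcal P^r(H)$. Comparison with $u_*\pm\|u_*\|_\infty$ shows that the $u_a$ are uniformly bounded. Hence they are equi-Lipschitz $O(a)$-solutions. By \eqref{stab}, $u_a=u_*+k_a+o(1)$ uniformly, for some constants $k_a$. On the other hand, $u_a$ is an exact solution for the potential $V+au_a$ at the level $c(V)$. Therefore
\[
c(V)=c(V+au_a)=c(V+au_*)+ak_a+o(a).
\]
By \eqref{dir} with $f=u_*$, the constants $k_a$ converge.
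\end{proof}

\section{The semigroup: nonconvex case}

Let $H$ satisfy (H1) and (H2), and put $c=c(H)$. We have
\[
\Phi_\lambda(H)=e^{\lambda c}\,\Phi_\lambda(H-c)+\Phi_\lambda(c).
\]
So replacing $H$ by $H-c$ only rescales time and removes the linear drift. In Sections 4.1 and 4.3 we may therefore assume that $c(H)=0$. We write $S_t^\lambda$ for the semigroup of $\Phi_\lambda(H)$.

A solution $u_*$ of $H(x,u_x)=0$ is fixed by every $S^\lambda_t$, so $\|S_t^\lambda u-u_*\|_\infty\leq\|u-u_*\|_\infty$. Let $u$ be $R$-Lipschitz, and put $B=1+\max_{|p|\leq R}|H|$. By (F3),
\begin{equation}\label{apriori}
u-t\,\Phi_\lambda(B)\leq S^\lambda_tu\leq u-t\,\Phi_\lambda(-B).
\end{equation}
Moreover, $S^\lambda_tu$ is $K$-Lipschitz with $K=\max\{|p|:H\leq B\}$, which does not depend on $\lambda$ or $t$.

\subsection{Comparison of two semigroups}

The next proposition is the basis of this section.

\begin{proposition}\label{pr-key}
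Given $R,\Lambda>0$, there is $C_0>0$ with the following property. If $u$ is $R$-Lipschitz and $0\leq\lambda<\mu\leq\Lambda$, then
\begin{equation}\label{key}
S^\mu_tu\leq S^\lambda_su+\frac{C_0\,(s-t)^2}{(\mu-\lambda)\max\{s,t\}}
\end{equation}
for all $s,t\geq0$ with $s+t>0$.
\end{proposition}

\begin{proof}
Define
\[
\varphi(t,s)=\max_{|h|\leq B}\big(s\,\Phi_\lambda(h)-t\,\Phi_\mu(h)\big)\geq0 .
\]
Let $s,t>0$. The derivative $se^{\lambda h}-te^{\mu h}$ changes sign exactly once on $\R$, from positive to negative. Hence the maximum is attained at a single point $h=h(t,s)$, which depends continuously on $(t,s)$. So $\varphi$ is $C^1$ in the open quadrant, with
\begin{equation}\label{dphi}
\varphi_t=-\Phi_\mu(h),\qquad\varphi_s=\Phi_\lambda(h).
\end{equation}

Step 1. We show that $S^\mu_tu-S^\lambda_su\leq\varphi(t,s)$. Fix $\eta>0$. The function
\[
F(x,t,s)=S^\mu_tu(x)-\big[S^\lambda_su(x)+\varphi(t,s)+\eta(t+s)\big]
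\]
attains its maximum on $M\times[0,+\infty)^2$, because both solutions are bounded. We have $\varphi(0,s)=s\Phi_\lambda(B)$ and $\varphi(t,0)=-t\Phi_\mu(-B)$. So \eqref{apriori} gives $F\leq0$ when $t=0$ or $s=0$.

Suppose that the maximum is attained at a point $(x,t,s)$ with $t,s>0$. Apply Lemma \ref{le-double} on $M\times(0,+\infty)^2$ to $S^\mu_tu(x)$ and to the function in brackets. Let $(p,a,b)$ be the resulting covector. The first function is independent of $s$ and is a subsolution, so
\[
b=0,\qquad a+\Phi_\mu(H(x,p))\leq0 .
\]
The function $S^\lambda_su(x)$ is independent of $t$ and is a supersolution, so
\[
a=\varphi_t+\eta,\qquad b-\varphi_s-\eta+\Phi_\lambda(H(x,p))\geq0 .
\]
By \eqref{dphi}, these relations say that
\[
\Phi_\mu(H(x,p))\leq\Phi_\mu(h)-\eta,\qquad\Phi_\lambda(H(x,p))\geq\Phi_\lambda(h)+\eta .
\]
Both $\Phi_\mu$ and $\Phi_\lambda$ are increasing, so $H(x,p)<h<H(x,p)$, which is absurd. Thus $F\leq0$ everywhere, and we let $\eta\to0$.

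Step 2. For $|h|\leq B$ and $0\leq\lambda\leq\Lambda$ we have
\[
|\Phi_\lambda(h)|\leq e^{\Lambda B}|h|,\qquad\partial_\lambda\Phi_\lambda(h)=\int_0^hye^{\lambda y}dy\geq\tfrac12e^{-\Lambda B}h^2 .
\]
Moreover,
\[
s\Phi_\lambda-t\Phi_\mu=(s-t)\Phi_\lambda-t(\Phi_\mu-\Phi_\lambda)=(s-t)\Phi_\mu-s(\Phi_\mu-\Phi_\lambda).
\]
Hence
\[
s\Phi_\lambda(h)-t\Phi_\mu(h)\leq e^{\Lambda B}|s-t|\,|h|-\tfrac12e^{-\Lambda B}(\mu-\lambda)\max\{s,t\}\,h^2 .
\]
Maximizing over $h$ gives \eqref{key} with $C_0=\frac12e^{3\Lambda B}$.
\end{proof}

We also need the classical recurrence property of nonexpansive semigroups \cite{DaS}. We include its short proof.

\begin{lemma}\label{le-rec}
Let $u$ be Lipschitz, $x\in M$, $\lambda\geq0$ and $\eta>0$. There is $\sigma_0>0$ such that, for all large $t$,
\[
\min_{0\leq\sigma\leq\sigma_0}S^\lambda_{t+\sigma}u(x)\leq\liminf_{s\to+\infty}S^\lambda_su(x)+4\eta .
\]
\end{lemma}

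\begin{proof}
The orbit of $u$ is bounded and equi-Lipschitz, so its $\omega$-limit set $\Omega\subset C(M)$ is compact. Choose $g\in\Omega$ such that $g(x)$ equals the lower limit in the statement. Choose also a finite $\eta$-net $f_1,\dots,f_m$ of $\Omega$.

For each $i$ there are times $t_i<t_i'$ at which the orbit is within $\eta$ of $f_i$ and of $g$, respectively. With $\sigma_i=t_i'-t_i$, nonexpansiveness gives $\|S^\lambda_{\sigma_i}f_i-g\|_\infty\leq2\eta$. For large $t$, the function $S_t^\lambda u$ is within $2\eta$ of some $f_i$. Then $\|S^\lambda_{t+\sigma_i}u-g\|_\infty\leq4\eta$. Take $\sigma_0=\max_i\sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-count}]
Fix a Lipschitz function $u$ and a point $x$. Let $\alpha(\lambda)\leq\beta(\lambda)$ be the lower and upper limits of $S_t^\lambda u(x)$ as $t\to+\infty$. Let $\lambda<\mu$ and $\eta>0$. By Proposition \ref{pr-key} and Lemma \ref{le-rec},
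\[
S^\mu_tu(x)\leq\alpha(\lambda)+4\eta+\frac{C_0\sigma_0^2}{(\mu-\lambda)t}
\]
for all large $t$. Hence
\[
\beta(\mu)\leq\alpha(\lambda)\qquad\text{whenever }\lambda<\mu .
\]
The open intervals $(\alpha(\lambda),\beta(\lambda))$ are therefore pairwise disjoint, and only countably many of them are nonempty.

Let $u$ run through a countable dense subset of $C(M)$ consisting of Lipschitz functions, and let $x$ run through a countable dense subset of $M$. For $\lambda$ outside one countable set, $S^\lambda_tu(x)$ converges for all these $u$ and $x$. Since the orbits are equi-Lipschitz, the convergence is uniform on $M$. By nonexpansiveness it extends to every $u\in C(M)$.
\end{proof}

\subsection{Generic convergence}

\begin{proof}[Proof of Theorem \ref{th-main}]
For $j\geq1$, let $\mathcal O_j$ be the set of $H\in\mathcal H^q$ for which there is $t>0$ with
\begin{equation}\label{Oj}
\sup\{\osc(T_tu-T_tv):u,v\text{ are $j$-Lipschitz}\}<1/j .
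\end{equation}
It is open by (F1). We show that it is dense.

Let $H\in\mathcal H^q$. Put $K=\max\{|p|:H\leq2+\max_{|p'|\leq j}|H|\}$. Fix a smooth compactly supported function $\zeta$ on $T^*M$ which equals $1$ for $|p|\leq K+1$.

By Theorem \ref{th-pot}, there are arbitrarily small $V\in C^\infty(M)$, with $\|V\|_\infty\leq1$, for which $H+V$ has a unique stationary solution up to constants. By Theorem \ref{th-count}, there are arbitrarily small $\lambda$ for which $H_1=\Phi_\lambda(H+V)$ is convergent. The Hamiltonians $H_1$ and $H+V$ have the same stationary solutions. So for the semigroup of $H_1$ we have $\osc(T_tu-T_tv)\to0$ for all $u,v$. The $j$-Lipschitz functions form a compact set modulo constants, and $T_t$ is nonexpansive. Hence this convergence is uniform, and \eqref{Oj} holds for $H_1$ and some $t$.

By (F3), the solutions for $H_1$ with $j$-Lipschitz initial values are $K$-Lipschitz in $x$. They are therefore also the solutions for
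\[
H_2=H+\zeta\,(H_1-H).
\]
Thus $H_2\in\mathcal O_j$. The difference $H_2-H$ is supported in a fixed compact set, and it tends to $0$ in $C^q$ as $V$ and $\lambda$ tend to $0$. This proves that $\mathcal O_j$ is dense.

Now let $H\in\bigcap_j\mathcal O_j$, and let $u_*$ solve \eqref{sta}. For Lipschitz $u$, the nonincreasing function $\osc(T_tu-u_*)$ takes values below $1/j$ for all large $j$, so it tends to $0$. By density the same holds for every $u\in C(M)$. Convergence follows from \eqref{osc}. Uniqueness follows by taking for $u$ another solution of \eqref{sta}.
\end{proof}

\subsection{Rate of convergence}

Let $r<\infty$ and $V\in\mathcal P^r(H)$. In this subsection we write $H$ for $H+V-c(H+V)$, and we fix a solution $u_*$ of $H(x,u_x)=0$.

\begin{lemma}\label{le-rate}
Given $R,\Lambda>0$ and $0<\theta_0<\frac1{r+2n+1}$, there is $C>0$ with the following property. Let $u$ be $R$-Lipschitz, and let $\delta,\kappa\in(0,1)$ and $\kappa t\geq C$. Then
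\[
\osc(S^\lambda_tu-u_*)\leq4\delta+C(\kappa t)^{-\theta_0/2}
\]
for all $\lambda\in[\kappa,\Lambda]$ outside a set of measure at most $C\kappa\,\delta^{-n-1}$.
\end{lemma}

\begin{proof}
We may assume that $u$ vanishes somewhere. Then all the functions $S^\lambda_su$ are bounded by one constant and are $K$-Lipschitz. We enlarge $K$ so that $u_*$ is $K$-Lipschitz too.

By \eqref{key} with $s=t$, the function $S_t^\lambda u$ is nonincreasing in $\lambda$. So $I(\lambda)=\int_MS^\lambda_tu\,dx$ is bounded and nonincreasing, and
\[
\int_\kappa^\Lambda\big(I(\lambda-\kappa)-I(\lambda+\kappa)\big)\,d\lambda\leq C\kappa .
\]
A nonnegative $2K$-Lipschitz function whose maximum exceeds $\delta$ has integral at least $\delta^{n+1}/C$. Hence, for $\lambda$ outside a set of measure $C\kappa\delta^{-n-1}$,
\begin{equation}\label{near}
0\leq S_t^{\lambda-\kappa}u-S_t^{\lambda+\kappa}u\leq\delta .
\end{equation}

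Fix such a $\lambda$. Put $f=S^\lambda_tu$ and $a=C_0/(\kappa t)$, where $C_0$ is the constant of Proposition \ref{pr-key} for $R$ and $\Lambda+1$. Define
\[
v(x)=\max_{s\geq0}\big(S^\lambda_su(x)-a(s-t)^2\big),\qquad w(x)=\min_{s\geq0}\big(S^\lambda_su(x)+a(s-t)^2\big).
\]
These functions are $K$-Lipschitz. By Proposition \ref{pr-key},
\[
S_t^{\lambda+\kappa}u\leq w\leq f\leq v\leq S_t^{\lambda-\kappa}u .
\]
So \eqref{near} gives $\|f-v\|_\infty\leq\delta$ and $\|f-w\|_\infty\leq\delta$.

The extrema defining $v$ and $w$ are attained at times $s$ with $|s-t|\leq Ca^{-1/2}$. These times are positive when $\kappa t$ is large. Let $p\in D^+v(x)$, and let $s$ be a maximizing time for $x$. Then $(p,2a(s-t))$ is a superdifferential of $(x,s)\mapsto S_s^\lambda u(x)$. Therefore $\Phi_\lambda(H(x,p))\leq C\sqrt a$. In the same way, $\Phi_\lambda(H(x,p))\geq-C\sqrt a$ for $p\in D^-w(x)$.

The functions $\Phi_\lambda^{-1}$, $0\leq\lambda\leq\Lambda$, are uniformly Lipschitz near $0$, and $a$ is small. Hence $v$ is an $\eps$-subsolution and $w$ is an $\eps$-supersolution, with $\eps=C(\kappa t)^{-1/2}$. The lemma now follows from \eqref{stab}.
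\end{proof}

\begin{proof}[Proof of Theorem \ref{th-rate}]
By \eqref{osc} and monotonicity, it suffices to bound $\osc(S^\lambda_tu-u_*)$ at the times $t=2^m$. It is also enough to treat countably many values of $\Lambda$, $R$, $\theta$ and $\gamma$.

(1) The condition $\theta<1/(2r+5n+3)$ is equivalent to $2\theta(r+2n+1)<1-(n+1)\theta$. So we can choose $\theta_0<1/(r+2n+1)$ with $\theta_0(1-(n+1)\theta)>2\theta$. Take
\[
\delta=t^{-\theta},\qquad\kappa=m^{-2}\delta^{n+1}.
\]
Then $(\kappa t)^{-\theta_0/2}\leq\delta$ for large $m$. The exceptional set of Lemma \ref{le-rate} has measure $O(m^{-2})$, and the Borel-Cantelli lemma gives the assertion.

(2) Take $\delta=m^{-\gamma}$ and $\kappa=t^{-1/2}$. Consider the $R$-Lipschitz functions vanishing at a fixed point of $M$. Rounding their values on a fine net of $M$ shows that they have a $\delta$-net with at most $(C/\delta)^{C\delta^{-n}}$ elements. This number is $e^{o(m)}$, because $\gamma n<1$. Apply Lemma \ref{le-rate} to every element of the net. The union of the exceptional sets has measure at most $e^{o(m)}2^{-m/2}$, which is summable. Outside this union, nonexpansiveness gives $\osc(S^\lambda_tu-u_*)\leq C\delta$ for all $R$-Lipschitz $u$. The Borel-Cantelli lemma finishes the proof.
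\end{proof}

\section{The L-O semigroup and the new L-O operator: positive definite case}

Let $L$ be as in Theorem \ref{th-ton}, with Hamiltonian $H$. In the time-independent case put $N=M$ and $G=H$. In the time-periodic case put $N=M\times\mathbb S^1$ and $G(x,t,p,e)=e+H(x,p,t)$. Let $\pi:M\times\R\to N$ be the natural projection. We identify a function on $N$ with its pullback under $\pi$.

We use the following results of weak KAM theory; see \cite{FatB,Ber,CIS}.
\begin{itemize}
\item[(T1)] Condition (E) holds. For each $V$ there are a Lipschitz solution $u_*$ on $N$ and a curve $\gamma_*:\R\to M$ along which $u_*$ is calibrated for $L-V+c$.
\item[(T2)] For $u\in C(M)$, the function $W(x,t)=T_tu(x)+ct$ solves $W_t+H+V=c$. It is Lipschitz on $M\times[1,+\infty)$, with a constant independent of $u$. The infimum in \eqref{LO} is attained. For $t\geq1$ the speeds of the minimizers are bounded independently of $u$ and $t$.
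\item[(T3)] If $\gamma$ is a minimizer for $T_tu(x)$, then $\partial_vL(x,\dot\gamma(t),t)\in D^+(T_tu)(x)$.
\end{itemize}
For a Hamiltonian which is convex in the momentum, a Lipschitz function is a subsolution if and only if it is one almost everywhere. In that case the subsolution inequality holds on $D^-$ as well as on $D^+$ \cite{FatB}. This has two consequences.
\begin{itemize}
\item[(T4)] A Lipschitz solution satisfies the equation with equality on $D^-$. If $g$ is Lipschitz and $|G(y,P)+V(y)-c|\leq\eps$ for all $y$ and $P\in D^-g(y)$, then $g$ is an $\eps$-solution.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{th-ton}]
Let $V$ belong to the set $\mathcal P$ of Proposition \ref{pr-stab}, and let $0<\theta<1/(r+2d+1)$, where $d=\dim N$. We absorb $V$ and $c$ into $L$, so that $V=0$ and $c=0$. No constant below depends on $u$.

The function $m(t)=\min_x(W-u_*)(x,t)$ is nondecreasing, and the corresponding maximum is nonincreasing. By (T2), the oscillation of $W-u_*$ on $M\times[1,+\infty)$ is at most a constant $D$. Put $m_\infty=\lim_{t\to+\infty}m(t)$ and $\bar u=u_*+m_\infty$. Because of the bound $D$, it suffices to prove the estimates for large times. They will show in particular that $\bar u$ is the limit of the operators in question.

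Step 1. Let $k$ be large, and an integer in the time-periodic case. Put $t_0=3k/2$ and $a=16(D+1)/k^2$. For $y\in N$ define
\[
g(y)=\min\{W(x,t)+a(t-t_0)^2:\ t\geq1,\ \pi(x,t)=y\}.
\]
On each fiber of $\pi$, the function $W$ varies by at most $D$, and there is a point with $|t-t_0|\leq1$. So every minimizing point satisfies $|t-t_0|\leq k/4$. It follows that $g$ is Lipschitz, with a constant independent of $k$.

Let $P\in D^-g(y)$, and let $(x,t)$ be a minimizing point for $y$. The function $W+a(t-t_0)^2-g$ is nonnegative and vanishes at $(x,t)$. Hence $\pi^*P-2a(t-t_0)\,dt\in D^-W(x,t)$. By (T4),
\[
|G(y,P)|=2a|t-t_0|\leq8(D+1)/k .
\]
Thus $g$ is a $C/k$-solution, and \eqref{stab} gives $\osc(g-u_*)\leq Ck^{-\theta}$. Taking $t=t_0$ in the definition of $g$ shows that $\min(g-u_*)\leq m(t_0)$. Therefore every $y\in N$ has a preimage $(x,t)$ with
\begin{equation}\label{visit}
\tfrac54k\leq t\leq\tfrac74k,\qquad W(x,t)\leq u_*(y)+m(t_0)+Ck^{-\theta}.
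\end{equation}
Since $m(t_0)\leq m_\infty$, this gives the upper bound $\tilde T_ku\leq\bar u+Ck^{-\theta}$, respectively $U_k^u\leq\bar u+Ck^{-\theta}$.

Step 2. Apply \eqref{visit} to $y=\pi(\gamma_*(0),0)$. In the time-periodic case the resulting time $t$ is an integer. Since $\gamma_*$ is calibrated, the function
\[
s\mapsto(W-u_*)(\gamma_*(s),t+s)
\]
is nonincreasing for $s\geq0$. Letting $s\to+\infty$ gives $m_\infty\leq m(t_0)+Ck^{-\theta}$. As $m$ is monotone, we obtain
\[
W(\cdot,t)\geq\bar u(\cdot,t)-Ct^{-\theta}\qquad\text{for all large }t .
\]
This proves the estimates for $\tilde T_t$ and $U^u_k$.

Step 3. Let $L$ be time-independent and $t\geq4$. Let $\gamma$ be a minimizer for $W(x,t)$, with constant energy $E$. For $\sigma=\pm\sqrt t$ put $\rho=1+\sigma/t$. The linear reparametrization of $\gamma$ on $[0,t+\sigma]$ has action $\int_0^t\rho L(\gamma,\dot\gamma/\rho)\,ds$. The derivative of the integrand at $\rho=1$ is $-E$, and its second derivative is bounded by (T2). Hence
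\[
-D\leq W(x,t+\sigma)-W(x,t)\leq-E\sigma+C\sigma^2/t ,
\]
so $|E|\leq C/\sqrt t$.

If $p$ is a subdifferential of $W(\cdot,t)$ at $x$, then (T3) forces $p=\partial_vL(x,\dot\gamma(t))$, and so $H(x,p)=E$. By (T4), $W(\cdot,t)$ is a $C/\sqrt t$-solution. Now \eqref{stab} and \eqref{osc} give $\|W(\cdot,t)-\bar u\|_\infty\leq Ct^{-\theta/2}$.
\end{proof}

\section{Examples}

The first example shows that Theorem \ref{th-count} is optimal.

\begin{example}\label{ex-count}
Let $\lambda_1,\lambda_2,\ldots\geq0$ be arbitrary, and let $e_j=(1,j)\in\Z^2$. Choose $\rho_j>0$ so small that $\rho_j|e_j|\to0$ and that $\Phi_{\lambda_j}^{-1}(s)$ is defined, with $|\Phi_{\lambda_j}^{-1}(s)|\leq2|s|$, for $|s|\leq\rho_j$. Put
\[
H(se_j)=\Phi_{\lambda_j}^{-1}(s),\qquad|s|\leq\rho_j .
\]
This defines a continuous function on a compact subset of $\R^2$. Extend it to a continuous coercive Hamiltonian $H(p)$ on $T^*\T^2$. Then
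\[
w(x,t)=\frac{\rho_j}{2\pi}\sin2\pi(e_j\cdot x-t)
\]
is a classical solution of $w_t+\Phi_{\lambda_j}(H(w_x))=0$. So none of the Hamiltonians $\Phi_{\lambda_j}(H)$ is convergent.
\end{example}

The second example shows that the parameter $\lambda$ cannot be dropped, and it bounds the exponents from above.

\begin{example}\label{ex-sharp}
Let $4\leq r<\infty$ and $1<\tau<r-2$. Let $\omega=(1,\alpha)$, where the denominators of the convergents of $\alpha$ satisfy $q_{i+1}\asymp q_i^\tau$. Then $|k\cdot\omega|\geq|k|^{-\tau}/C$ for all $k\in\Z^2\setminus\{0\}$, and
\begin{equation}\label{res}
|k\cdot\omega|\leq C|k|^{-\tau}
\end{equation}
for infinitely many $k$. Let $H(p)$ be a smooth coercive Hamiltonian on $T^*\T^2$ with $H(p)=\omega\cdot p$ for $|p|\leq2$.

For $V\in C^r(\T^2)$, solve $\omega\cdot\nabla u_*+V=\int V$ by Fourier series. Since $r-1-\tau>1$, the Cauchy-Schwarz inequality gives
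\[
\|\nabla u_*\|_\infty\leq C\sum_{k\neq0}|k|^{1+\tau}|\hat V(k)|\leq C\|V\|_{C^r}.
\]
So for all $V$ in a $C^r$ neighborhood of $0$, the function $u_*$ is a $1$-Lipschitz classical solution for $H+V$, with $c=\int V$. Fix such a $V$. For $k$ as in \eqref{res}, put
\[
\psi_k(x)=\frac{1-\cos(2\pi k\cdot x)}{2\pi|k|},\qquad\eps_k=\frac{|k\cdot\omega|}{|k|}\leq C|k|^{-1-\tau}.
\]
Then $\psi_k$ is $1$-Lipschitz, $|\omega\cdot\nabla\psi_k|\leq\eps_k$, and $\osc\psi_k=1/(\pi|k|)$.

(a) The function $u_*+\psi_k$ is an $\eps_k$-solution. So the estimate of Theorem \ref{th-pot}(2) fails for $\theta>1/(1+\tau)$.

(b) Let $\psi(x)$ be the distance from $x$ to $0$ in $\T^2$, and let $u=u_*+\psi$. Denote by $S_t^\lambda$ the semigroup of $\Phi_\lambda(H+V-c)$. Then $S^0_tu=u_*+\psi(\cdot-t\omega)$. So $H+V$ is not convergent for any $V$ in the neighborhood.

(c) Let $\lambda>0$. We have $\psi_k\leq\psi$, and $h\leq\Phi_\lambda(h)\leq h+C_\lambda h^2$ for $|h|\leq|\omega|$. The comparison principle gives
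\[
\psi_k(\cdot-t\omega)-C_\lambda\eps_k^2t\leq S^\lambda_tu-u_*\leq\psi(\cdot-t\omega).
\]
Hence $\osc(S_t^\lambda u-u_*)\geq1/(2\pi|k|)$ at a time $t$ comparable to $|k|^{1+2\tau}$. For $V\in\mathcal P^r(H)$, any limit of $S_t^\lambda u$ has the form $u_*+\mathrm{const}$. So the estimate of Theorem \ref{th-rate}(1) fails for every $\lambda$ if $\theta>1/(1+2\tau)$.

Taking $\tau$ close to $r-2$ yields the bounds $1/(r-1)$ and $1/(2r-3)$ stated in the Introduction.
\end{example}

The last example shows that Theorem \ref{th-ton} cannot hold for all potentials. For arbitrarily slow convergence in the discounted problem, compare \cite{Ni}.

\begin{example}\label{ex-slow}
Let $\phi(t)>0$ be any function tending to $0$ as $t\to+\infty$. On $\mathbb S^1$, choose distinct nonzero points $x_j\to0$ and a smooth function $U_0\geq0$ which vanishes exactly at $0$ and at the $x_j$. Let $b_j>0$ be the distance from $0$ to $x_j$ for the length element $\sqrt{2U_0}\,|dx|$. Choose $t_j\to+\infty$ with $j\phi(t_j)\leq b_j/2$.

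Adding sufficiently small bumps to $U_0$, we obtain a smooth function $U\geq U_0$ which vanishes only at $0$ and satisfies $U(x_j)\leq b_j/(2t_j)$. Let $L(x,v)=\frac12v^2+U(x)$ and $u=0$. Then $c=0$, and $\bar u$ is the distance from $0$ for the length element $\sqrt{2U}\,|dx|$. In particular $\bar u(x_j)\geq b_j$. The constant curve at $x_j$ gives
\[
\tilde T_{t_j}u(x_j)\leq T_{t_j}u(x_j)\leq b_j/2 .
\]
So at time $t_j$ both operators are at distance at least $j\phi(t_j)$ from their limit.
\end{example}

\end{document}
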